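\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\C{\mathbf{C}}\def\A{\mathbf{A}}
\def\G{\mathbf{G}}\def\O{\mathcal{O}}\def\Sc{\mathcal{S}}\def\He{\mathcal{H}}
\def\CH{\mathrm{CH}}\def\SC{\mathrm{SC}}\def\Sp{\mathrm{Sp}}\def\Mp{\mathrm{Mp}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}
\def\tr{\operatorname{tr}}\def\diag{\operatorname{diag}}\def\Nm{\mathrm{N}}

\title[Special cycles above the middle codimension]{Special cycles above the middle codimension on orthogonal Shimura varieties, with an application to products of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

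\begin{document}

\begin{abstract}
We study special cycles modulo rational equivalence on orthogonal Shimura varieties of even dimension $n$ over a totally real field $F\neq\Q$. We show that if a system of Hecke eigenvalues appears for the first time in codimension $g>n/2$, then its standard $L$-function vanishes at $g-n/2$. It follows that, in every codimension, special cycles have no generic component, as the conjectures of Beilinson and Bloch lead one to expect. As an application, we prove the Bloch--Beilinson conjecture on the Albanese kernel for the special zero-cycles on the square of a Shimura curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The conjectures of Beilinson and Bloch (\cite{Beilinson}, \cite{Bloch}) predict that an algebraic cycle on a smooth projective variety over a number field is torsion as soon as its cohomology class and its Abel--Jacobi invariant vanish. By a theorem of Mumford \cite{Mumford}, this fails over $\C$ for zero-cycles on any surface with a nonzero holomorphic $2$-form. A proof must therefore produce rational equivalences from arithmetic. Beyond codimension one this has been done only in special situations (e.g.\ \cite{Love}, \cite{GazakiLove}, \cite{Qiu}).

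In this article we produce such equivalences among the special cycles of orthogonal Shimura varieties of any even dimension, at any level and in any codimension. In particular, we settle the conjecture for the special zero-cycles on the square of a Shimura curve.

\subsection{Special cycles and standard $L$-functions}

Let $F$ be a totally real field of degree $d\geq2$, with ring of adeles $\A$. Let $V$ be a quadratic space over $F$ of signature $(n,2)$ at one real place $v_1$ and positive definite at the others, with $n\geq 2$ even. Let $X$ be a Shimura variety of neat level for $\SO(V)$. It is smooth and projective of dimension $n$. Each totally positive subspace of $V$ of dimension $r$ gives cycles of codimension $r$ on $X$, defined over $F$ \cite{Kudla}. Together with their products by powers of the Hodge class $c$, they span subspaces
\[ \SC^g\subseteq \CH^g(X)\otimes\C,\qquad 0\leq g\leq n. \]

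The image of $\SC^g$ in cohomology has been much studied by means of the theta correspondence (cf.\ \cite{Kudla}, \cite{BMM}). On unitary Shimura varieties of odd dimension, Li and Liu \cite{LiLiu} used heights to show, under certain hypotheses, that some homologically trivial special cycles are nonzero. These methods detect cycles, and do not show that a cycle which escapes detection is zero. That is our concern here.

Let $\He$ be the spherical Hecke algebra of $\mathrm{O}(V)$ outside a finite set of places. A character $\lambda$ of $\He$ has Satake parameters $t_{\lambda,\mathfrak p}\in \mathrm{O}_{n+2}(\C)$ and partial Euler products $L^S(s,\lambda)$. We do not assume that $\lambda$ is automorphic. We say that $\lambda$ \emph{occurs} in an $\He$-module if it lies in its support, after discarding finitely many more places if necessary. Our first main result is the following.

\begin{theorem}[Theorem \ref{support}]\label{introA}
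Let $n/2<g\leq n$. If $\lambda$ occurs in $\SC^g/c\cdot\SC^{g-1}$, then for $S$ large enough $L^S(s,\lambda)$ has a meromorphic continuation to $\C$ and vanishes at $s=g-n/2$.
\end{theorem}

Call $\lambda$ \emph{generic} if almost all the $t_{\lambda,\mathfrak p}$ are the Satake parameters of an isobaric sum of unitary cuspidal representations of general linear groups, none of which is the trivial character. A generic system is expected to contribute only to $H^n(X)$, and to carry no Tate class over $F$. Since $n$ is even, the conjectures predict that it carries no algebraic cycle over $F$ at all. We confirm this for special cycles.

\begin{corollary}[Corollary \ref{generic}]\label{introB}
If $\lambda$ is generic, then the localization $\SC^g_\lambda$ is zero for every $g$.
\end{corollary}

\subsection{Zero-cycles on products of Shimura curves}

Let $B$ be a quaternion algebra over $F$ whose only split real place is $v_1$, and let $C/F$ be a Shimura curve of neat level for $PB^\times$. For $P\in C(\overline F)$, let $\xi_P$ be the canonical class of the component of $P$, scaled to have degree one. We call a closed point of $C\times C$ \emph{special} if its two coordinates have complex multiplication by the same quadratic extension of $F$.

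\begin{theorem}[Theorem \ref{product}]\label{introC}
Let $P,Q$ be points of $C$ with complex multiplication by the same field, defined over a finite Galois extension $H/F$. Then
\[ \sum_{\sigma\in\mathrm{Gal}(H/F)}(P^\sigma-\xi_{P^\sigma})\times(Q^\sigma-\xi_{Q^\sigma})=0\quad\text{in }\CH^2(C\times C)\otimes\Q. \]
Hence a zero-cycle supported on special points is torsion if it has degree zero and torsion Albanese image on each geometric component.
\end{theorem}

There is no condition on the conductors of $P$ and $Q$. Corollary \ref{elliptic} gives a consequence for products of elliptic curves.

\begin{remark}\leavevmode
\begin{enumerate}
\item For general $X$ we do not prove the conjecture for the whole of $\SC^g$. We do not show that every system occurring in $\SC^g$ is automorphic, and we do not treat the nongeneric automorphic ones. For $C\times C$, both points are dealt with by using the motive of $C$.
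\item Theorem \ref{introC} is about closed points over $F$. We make no claim about the individual terms of the sum.
\end{enumerate}
\end{remark}

We now outline the proof of Theorem \ref{introA}. We argue by duality. A linear form on $\SC^g/c\cdot\SC^{g-1}$ turns Kudla's generating series into a holomorphic cusp form on $\Sp_{2g}(\A)$. Yuan, Zhang and Zhang \cite{YZZ} proved this assuming convergence, and Bruinier and Westerholt-Raum \cite{BR} proved convergence for $F=\Q$. We include a proof of convergence over $F$, by the method of Pollack \cite{Pollack}. Locally, the cusp form is a theta lift from $V$ at each finite place and from a definite space at each real place. These local spaces form an incoherent collection in the sense of Kudla and Rallis \cite{KR}. If $L^S(s,\lambda)$ did not vanish at $g-n/2$, the standard $L$-function of the cusp form would have a pole there. By \cite{KR} the form would then be a global theta lift, which incoherence forbids. For $g=n=2$ and $V$ of square discriminant, this obstruction is the parity condition for Yoshida lifts (cf.\ \cite{Roberts}).

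\subsection{Organization of the article}

Section \ref{sec2} recalls the generating series and proves that it converges. Section \ref{sec3} contains the proofs of Theorem \ref{introA} and Corollary \ref{introB}. In Section \ref{sec4} we apply them to products of Shimura curves.

\section{Generating series of special cycles}\label{sec2}

The aim of this section is to show that every linear form on a Chow group of $X$ gives an automorphic form. Since we pass to subspaces of $V$, we allow here any $n\geq1$. We write $\O$ for the ring of integers of $F$, and $\tr$ and $\Nm$ for the trace and norm to $\Q$. From now on, Chow groups are taken over $\C$ and with complex coefficients. The rational Chow groups over $F$ inject into them.

\subsection{Special cycles}

Let $\G=\SO(V)$, let $\mathcal D$ be the space of oriented negative planes in $V_{v_1}$ and let $K\subseteq\G(\A_f)$ be a neat compact open subgroup, so that $X(\C)=\G(F)\backslash\mathcal D\times\G(\A_f)/K$. Let $c\in\CH^1(X)$ be the class of the dual of the tautological line bundle. A totally positive subspace $W\subseteq V$ and an element $h\in\G(\A_f)$ give a finite map $i_h$ to $X$ from the Shimura variety of $\G_W=\SO(W^\perp)$ of level $\G_W(\A_f)\cap hKh^{-1}$. We denote by $Z(W,h)$ the pushforward of the fundamental class.

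Let $V_f=V\otimes\A_f$ and let $\varphi\in\Sc(V_f^g)^K$ be a $K$-invariant Schwartz--Bruhat function, with $g\leq n$. For a totally positive semidefinite matrix $T\in\mathrm{Sym}_g(F)$ of rank $r$, put
\[ Z(T,\varphi)=c^{g-r}\sum_{h\in\G_W(\A_f)\backslash\G(\A_f)/K}\varphi(h^{-1}x)\,Z(W,h). \]
Here $x\in V^g$ satisfies $\frac12(x_i,x_j)=T_{ij}$, and $W$ is its span, which has dimension $r$ because $V$ is anisotropic. The class is zero if there is no such $x$. The following properties are standard (\cite{Kudla}, \cite{YZZ}). The $Z(T,\varphi)$ span $\SC^g$. For $a\in\GL_g(F)$ one has
\begin{equation}\label{inv}
Z({}^taTa,\varphi)=Z(T,\varphi(\,\cdot\,a)),\qquad Z(\diag(T',0),\varphi)=c\cdot Z(T',\varphi(\,\cdot\,,0)).
\end{equation}
If $T'$ is definite of size $g-1$ and is represented by $x'$, with span $W$, then
\begin{equation}\label{ind}
Z(\diag(T',t),\varphi)=\sum_{h\in\G_W(\A_f)\backslash\G(\A_f)/K} i_{h*}\,Z_{W^\perp}\big(t,\;y\mapsto\varphi(h^{-1}x',h^{-1}y)\big).
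\end{equation}

Let $\omega$ be the Weil representation of $\Mp_{2g}$ for the standard additive character $\psi$. For a linear form $\ell$ on $\CH^g(X)$, consider the formal series
\[ \Theta_\ell(\varphi)(\gamma)=\sum_{T}\ell\big(Z(T,\omega(\gamma_f)\varphi)\big)\,W_T(\gamma_\infty),\qquad\gamma\in\Mp_{2g}(\A), \]
where $W_T$ is the Whittaker function of parallel weight $n/2+1$ corresponding to $e^{2\pi i\tr \mathrm{Tr}(T\tau)}$.

\begin{theorem}[\cite{YZZ}]\label{yzz}
If $\Theta_\ell(\varphi)$ converges absolutely for every $\varphi$, then each $\Theta_\ell(\varphi)$ is a holomorphic automorphic form of weight $n/2+1$. This hypothesis is satisfied when $g=1$.
\end{theorem}

The theorem is stated in \cite{YZZ} for $\mathrm{GSpin}(V)$. Our cycles pull back to theirs, and the pullback is injective.

\subsection{A quantitative Sturm bound}

Fix a finite set $\Sigma\subseteq\A_f^\times$ of representatives of the class group of $F$. Write $m(\alpha)=\diag(\alpha,\alpha^{-1})$, and let $\mathcal C$ be the inverse image in $\Mp_2(\A_f)$ of $m(\Sigma)\SL_2(\widehat\O)$. A holomorphic automorphic form $f$ on $\Mp_2(\A)$ of parallel weight $\kappa>0$ gives, for each $\gamma\in\mathcal C$, a classical form $f_\gamma(\tau)=\sum_t a_t(\gamma)e^{2\pi i\tr(t\tau)}$.

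\begin{lemma}\label{sturm}
Let $R\geq2$ be an integer such that $a_t(\gamma)=0$ for all $\gamma\in\mathcal C$ and $t\notin R^{-1}\O$. There is a constant $C_0$, depending only on $F$, $\Sigma$ and $\kappa$, such that for all $t$ and all $\gamma\in\mathcal C$,
\[ |a_t(\gamma)|\leq C_0R^d(1+\tr t)^{d\kappa}\sup\{|a_u(\gamma')|\;:\;\gamma'\in\mathcal C,\ \tr u\leq C_0\log R\}. \]
\end{lemma}

\begin{proof}
By reduction theory there is $\eta>0$ such that every pair $(\tau,\gamma)$ is $\SL_2(F)$-equivalent to a pair $(\tau',\gamma')$ with $\gamma'\in\mathcal C$ and $\mathrm{Im}\,\tau'_v\geq\eta$ for all $v$. Let $\mu<\infty$ be the supremum of $|f_{\gamma'}(\tau')|$ over such pairs.

Suppose that $\gamma\in\mathcal C$ and that $\mathrm{Im}\,\tau_v=y\leq1$ for all $v$. Then $\Nm(\mathrm{Im}\,\tau')\ll y^{-d}$. The invariance of $\Nm(\mathrm{Im}\,\tau)^{\kappa/2}|f_\gamma(\tau)|$ gives $|f_\gamma(\tau)|\ll y^{-d\kappa}\mu$. Averaging over $\mathrm{Re}\,\tau$ with $y=(1+\tr t)^{-1}$, we get
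\begin{equation}\label{hecke}
|a_t(\gamma)|\ll(1+\tr t)^{d\kappa}\mu .
\end{equation}
For $j\geq 1$ there are $O((Rj)^d)$ totally nonnegative $t\in R^{-1}\O$ with $\tr t\leq j$. Split the Fourier series at $\tr t=b$ and use \eqref{hecke} in the tail. This gives
\[ \mu\ll R^d\sup_{\gamma',\ \tr u\leq b}|a_u(\gamma')|+R^de^{-\pi\eta b}\mu. \]
If $b$ is a large enough multiple of $\log R$, the last term can be absorbed in the left hand side. We conclude by \eqref{hecke}.
\end{proof}

\subsection{Convergence}

The argument below combines Lemma \ref{sturm} with reduction theory, as in \cite{Pollack}.

\begin{proposition}\label{conv}
For every $\ell$ and $\varphi$, the series $\Theta_\ell(\varphi)$ converges absolutely, and hence is automorphic.
\end{proposition}

\begin{proof}
Let $\Sc\subseteq\Sc(V_f^g)^K$ be a finite dimensional subspace containing $\varphi$ and stable under the inverse image of $\Sp_{2g}(\widehat\O)$. We give it the $L^2$-norm. A semidefinite matrix $T$ and an element $a\in\GL_g(\A_f)$ define a quadratic $\O$-lattice $M=(a\widehat\O^g\cap F^g,T)$. Put
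\[ b(M)=\sup\{|\ell(Z(T,\phi(\,\cdot\,a)))|\;:\;\phi\in\Sc,\ \|\phi\|\leq1\}. \]
By \eqref{inv}, this depends only on the isometry class of $M$. Let $D(M)$ be the norm of the discriminant ideal of $M$ modulo its radical. We claim that, for some $A$,
\begin{equation}\label{growth}
b(M)\ll\max(1,D(M))^A .
\end{equation}
Taking $a$ fixed, this bounds the coefficients of $\Theta_\ell(\varphi)$ by a polynomial in $T$, and so proves the proposition.

We prove \eqref{growth} by induction on $g$, the case $g=0$ being trivial. For degenerate $M$ it follows from \eqref{inv} and the induction hypothesis for the linear form $\ell(c\,\cdot)$. To treat definite $M$, choose an $\widehat\O$-lattice $\mathcal B\subseteq V_f$ and an integer $N\geq1$ such that $N(\mathcal B,\mathcal B)\subseteq2\widehat\O$ and such that the elements of $\Sc$ are supported on $\mathcal B^g$ and invariant under translation by $N\mathcal B^g$. If $b(M)\neq0$, then $NT$ is integral on $M$. So $D(M)\gg1$, and only finitely many such definite $M$ have $D(M)$ below a given bound.

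Suppose now that $M$ is definite, that $b(M)\neq0$ and that $D=D(M)$ is large. By Minkowski's theorem for the dual lattice, $M$ has a primitive sublattice $M'$ of rank $g-1$ with
\[ 1\ll D':=D(M')\ll D^{1-1/g}. \]
After a change of basis we may write $M'=(a'\widehat\O^{g-1}\cap F^{g-1},T')$ and
\begin{equation}\label{shape}
T=\diag(T',t),\qquad a=\begin{pmatrix}a'&u\\0&\alpha\end{pmatrix},\qquad u\in\A_f^{g-1},\ \alpha\in\Sigma .
\end{equation}
Then $D\asymp D'\,\Nm(t)$. Scaling the last basis vector by a unit, we may assume $\tr t\ll\Nm(t)^{1/d}\ll D^{1/d}$.

Let $x'\in V^{g-1}$ represent $T'$ and let $W$ be its span. For $\phi\in\Sc$ and $h\in\G(\A_f)$, define a function on $W_f\times W^\perp_f$ by
\[ \Psi_{h,\phi}(w,y)=\phi\big(h^{-1}x'a',\,h^{-1}(w+y)\big). \]
By Theorem \ref{yzz} for divisors, the finite sum
\[ f_{\phi,w}=\sum_{h\in\G_W(\A_f)\backslash\G(\A_f)/K}\Theta_{\ell\circ i_{h*}}\big(\Psi_{h,\phi}(w,\cdot)\big) \]
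is a holomorphic automorphic form on $\Mp_2(\A)$ of weight $\kappa=(n+3-g)/2$. Write $w=x'u$. By \eqref{ind}, for all $t$, $u$ and $\alpha$, its coefficient $a_t(m(\alpha))$ has absolute value $|\alpha|^\kappa|\ell(Z(T,\phi(\,\cdot\,a)))|$, with $T$ and $a$ as in \eqref{shape}.

We also need the coefficients at $m(\alpha)k$, for $k$ above $\SL_2(\widehat\O)$. Let $\phi_k\in\Sc$ be the transform of $\phi$ under $k$ acting in the last variable. Since $\omega_V=\omega_W\otimes\omega_{W^\perp}$, we have
\[ (1\otimes\omega_{W^\perp}(k))\Psi_{h,\phi}=(\omega_W(k)^{-1}\otimes1)\Psi_{h,\phi_k}. \]
Let $\Lambda=Nx'a'\widehat\O^{g-1}\subseteq W_f$, and let $\Lambda^\sharp$ be its dual with respect to $\psi$. Then $[\Lambda^\sharp:\Lambda]\ll D'$. By the choice of $N$, for all $h$ and $y$ the function $\Psi_{h,\phi_k}(\cdot,y)$ is supported on $\Lambda^\sharp$ and invariant under $\Lambda$. The operator $\omega_W(k)$ acts unitarily on the space of such functions. Hence
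\[ f_{\phi,w}(\,\cdot\,k)=\sum_{w'\in\Lambda^\sharp/\Lambda}e_{w'}f_{\phi_k,w'},\qquad\text{with }\sum|e_{w'}|^2\leq1. \]

Consequently, if $\|\phi\|\leq 1$, each coefficient $a_{t_1}(\gamma)$ of $f_{\phi,w}$ with $\gamma\in\mathcal C$ is $O(D'^{1/2}\sup b(M_1))$. Here $M_1$ runs over the lattices of the shape \eqref{shape} with $t$ replaced by $t_1$. If $t_1\neq0$, the discriminant ideal of $M_1$ is $t_1\alpha^2$ times that of $M'$, and it has bounded denominator when $b(M_1)\neq 0$. So Lemma \ref{sturm} applies with some $R\ll D'$, and $D(M_1)\asymp D'\,\Nm(t_1)$. If $t_1=0$, then $M_1$ modulo its radical contains $M'$, so $D(M_1)\leq D'$. Lemma \ref{sturm} therefore bounds $b(M)$ in terms of lattices with $D(M_1)\ll D'(\log R)^d$. With $\theta=1-1/(2g)$ and a suitable constant $A_0$, we obtain for all large $D$
\[ b(M)\leq D^{A_0}\sup\{b(M_1)\;:\;D(M_1)\leq D^\theta\}. \]
Choose $A\geq A_0/(1-\theta)$ such that \eqref{growth} holds for degenerate lattices. Iterating the last inequality proves \eqref{growth} in general.
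\end{proof}

\section{Hecke eigensystems and standard $L$-functions}\label{sec3}

This section is devoted to the proof of Theorem \ref{introA}. We assume again that $n$ is even and put $m=n/2+1$. Then $\dim V=2m$, and $\omega$ is a representation of $\Sp_{2g}$. Let $\chi$ be the quadratic character attached to the discriminant of $V$.

\subsection{The theta correspondence}

Let $S$ be a finite set of places containing the archimedean ones, those above $2$ and those ramified over $\Q$. We require that for $\mathfrak p\notin S$ the group $K$ has as a factor the stabilizer $K_{\mathfrak p}$ of a self-dual lattice $L_{\mathfrak p}$. Let $\He_{\mathfrak p}$ be the algebra of $\mathrm O(L_{\mathfrak p})$-invariants in the spherical Hecke algebra of $\G(F_{\mathfrak p})$, and let $\He^S=\bigotimes_{\mathfrak p\notin S}\He_{\mathfrak p}$. This algebra acts on $\CH^*(X)$, commutes with multiplication by $c$, and satisfies $\tau Z(T,\varphi)=Z(T,\tau\varphi)$ for $\tau\in\He^S$. A character $\lambda$ does not occur in a module if and only if, for every element $z$ and every $S$, there is $\tau\in\He^S$ with $\lambda(\tau)\neq0$ and $\tau z=0$.

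Let $\He'_{\mathfrak p}$ be the spherical Hecke algebra of $\Sp_{2g}(F_{\mathfrak p})$ and $\varphi^0_{\mathfrak p}$ the characteristic function of $L_{\mathfrak p}^g$. For $j\geq0$, put $[j]=\diag(\Nm\mathfrak p^{j},\Nm\mathfrak p^{j-1},\dots,\Nm\mathfrak p^{-j})$. We will use the following three results.

\begin{theorem}[\cite{Rallis}]\label{rallis}\leavevmode
\begin{enumerate}
\item If $g\geq m$, the map $t\mapsto\chi(\mathfrak p)(t\oplus[g-m])$ on Satake parameters defines a homomorphism $r:\He'_{\mathfrak p}\to\He_{\mathfrak p}$, and $\tau'\varphi^0_{\mathfrak p}=r(\tau')\varphi^0_{\mathfrak p}$.
\item If $g<m$, the map $t'\mapsto\chi(\mathfrak p)t'\oplus[m-g-1]$ defines a homomorphism $r:\He_{\mathfrak p}\to\He'_{\mathfrak p}$, and $\tau\varphi^0_{\mathfrak p}=r(\tau)\varphi^0_{\mathfrak p}$.
\end{enumerate}
\end{theorem}

In the first case $r$ is surjective, since $\He_{\mathfrak p}$ is generated by the coefficients of the characteristic polynomial of $t$.

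\begin{theorem}[{\cite[\S7.2]{KR}}]\label{pole}
Let $\Pi$ be a cuspidal automorphic representation of $\Sp_{2g}(\A)$, unramified outside $S$. The standard $L$-function $L^S(s,\Pi\times\chi)$ is meromorphic on $\C$. If it has a pole at an integer $s_0\geq1$, then there is a quadratic space $V'$ over $F$, of dimension $2g+2-2s_0$ and character $\chi$, such that $\Pi$ has a nonzero theta lift to $\mathrm O(V')$.
\end{theorem}

\begin{theorem}[\cite{SunZhu}]\label{dich}
Let $v$ be a finite or real place. Let $V_1,V_2$ be quadratic spaces over $F_v$ of dimension $2m\leq2g$ with the same discriminant. If an irreducible representation of $\Sp_{2g}(F_v)$ is a quotient of both $\Sc(V_1^g)$ and $\Sc(V_2^g)$, then $V_1\simeq V_2$.
\end{theorem}

This is a case of the conservation relations: the dimensions of first occurrence in two distinct Witt towers of the same discriminant add up to at least $4g+4$.

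\begin{lemma}\label{incoh}
Let $g\geq m$ and let $\Pi$ be a cuspidal automorphic representation of $\Sp_{2g}(\A)$, unramified outside $S$. Suppose that $\Pi_{\mathfrak p}$ is a quotient of $\Sc(V_{\mathfrak p}^g)$ at every finite place, and that $\Pi_v$ is the lowest weight representation of scalar weight $m$ at every real place. Then $L^S(s,\Pi\times\chi)$ is holomorphic at $s=g-m+1$.
\end{lemma}

\begin{proof}
If not, Theorem \ref{pole} gives a space $V'$ of dimension $2m$ with the same discriminant as $V$. After changing the sign of its form if necessary, every $\Pi_v$ is a quotient of $\Sc(V_v'^g)$. At a real place, $\Pi_v$ is also a quotient of the Weil representation of the positive definite space of dimension $2m$, being the direct summand generated by the Gaussian. By Theorem \ref{dich}, the space $V'$ is totally positive and $V'_{\mathfrak p}\simeq V_{\mathfrak p}$ for all finite $\mathfrak p$. So $V$ and $V'$ are isometric at every place except $v_1$. There they have signatures $(n,2)$ and $(n+2,0)$, and hence opposite Hasse invariants. This contradicts Hilbert reciprocity.
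\end{proof}

\subsection{The support of the special cycles}

Put $Q^g=\SC^g/c\cdot\SC^{g-1}$ for $g\geq1$, and $Q^0=\C\cdot[X]$.

\begin{theorem}\label{support}
Suppose that $\lambda$ occurs in $Q^g$, and let $S$ be large enough.
\begin{enumerate}
\item If $g\geq m$, then $L^S(s,\lambda)$ is meromorphic on $\C$ and vanishes at $s=g-m+1=g-n/2$.
\item If $g<m$, there is a cuspidal automorphic representation $\Pi$ of $\Sp_{2g}(\A)$ such that $t_{\lambda,\mathfrak p}=\chi(\mathfrak p)t_{\Pi,\mathfrak p}\oplus[m-g-1]$ for all $\mathfrak p\notin S$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $g=0$, assertion (2) gives the Satake parameters of the trivial representation. Let $g\geq1$. For $\varphi\in\Sc(V_f^g)^K$, let $Q_\varphi\subseteq Q^g$ be the span of the classes $Z(T,\omega(\gamma)\varphi)$, for all $T$ and all $\gamma\in\Sp_{2g}(\A_f)$. Take $S$ so large that $\varphi$ has component $\varphi^0_{\mathfrak p}$ at each $\mathfrak p\notin S$. By Theorem \ref{rallis}, $Q_\varphi$ is stable under $\He^S$.

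Extend a linear form on $Q_\varphi$ to a linear form $\ell$ on $\CH^g(X)$ vanishing on $c\cdot\SC^{g-1}$. The series $\Theta_\ell(\varphi)$ depends only on the given linear form, and determines it. By Proposition \ref{conv} it is a holomorphic automorphic form whose weight and level do not depend on $\ell$. Hence $Q_\varphi$ is finite dimensional.

The spaces $Q_\varphi$ span $Q^g$. So we can choose $\varphi$, $S$ and $\ell$ in such a way that $\ell$ restricts to a nonzero $\lambda$-eigenvector for $\He^S$ in the dual of $Q_\varphi$. By \eqref{inv}, all singular Fourier coefficients of $\Theta_\ell(\phi)$ vanish, for every $\phi$. Therefore $\Theta_\ell$ is an $\Sp_{2g}(\A_f)$-equivariant map from $\Sc(V_f^g)^K$ to the holomorphic cusp forms of weight $m$.

Let $\Pi$ be an irreducible cuspidal representation onto which $\Theta_\ell(\varphi)$ has a nonzero projection. It is unramified outside $S$, and its archimedean components have scalar lowest weight $m$. Averaging over $K$, applying $\Theta_\ell$ and projecting to $\Pi$ shows that each $\Pi_{\mathfrak p}$ is a quotient of $\Sc(V_{\mathfrak p}^g)$. Moreover
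\[ \Theta_\ell(\tau\varphi)=\lambda(\tau)\Theta_\ell(\varphi)\qquad(\tau\in\He^S). \]
If $g<m$, assertion (2) follows from Theorem \ref{rallis}(2). If $g\geq m$, Theorem \ref{rallis}(1) gives
\[ L^S(s,\Pi\times\chi)=L^S(s,\lambda)\prod_{j=m-g}^{g-m}\zeta_F^S(s+j). \]
This proves the meromorphic continuation. At $s=g-m+1$, the factor with $j=m-g$ has a pole and the other zeta factors are finite and nonzero. The left hand side is holomorphic there by Lemma \ref{incoh}. Hence $L^S(s,\lambda)$ vanishes at this point.
\end{proof}

\begin{corollary}\label{generic}
A generic system $\lambda$ does not occur in $\SC^g$, for any $g$. In particular $\SC^g_\lambda=0$.
\end{corollary}

\begin{proof}
By induction on $g$, it suffices to show that $\lambda$ occurs in no $Q^g$. Let $\pi_1\boxplus\dots\boxplus\pi_r$ be the isobaric sum attached to $\lambda$. The functions $L^S(s,\pi_i)$ have no zero with $\mathrm{Re}\,s\geq1$ (\cite{JS76}, \cite{JS81}). This excludes $g\geq m$.

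Suppose that $g<m$, and let $\Pi$ be as in Theorem \ref{support}(2). By \cite{CFK}, almost all the $t_{\Pi,\mathfrak p}$ are the Satake parameters of an automorphic representation of $\GL_{2g+1}(\A)$. Thus almost all the $t_{\lambda,\mathfrak p}$ are those of a representation induced from cuspidal data that include the characters $|\cdot|^j$, $|j|\leq m-g-1$. By \cite{JS81}, the cuspidal data are determined by almost all Satake parameters. So some $\pi_i$ is the trivial character, contrary to the definition of generic.
\end{proof}

\section{Products of Shimura curves}\label{sec4}

We now apply Theorem \ref{support} with $g=n=2$. Let $U\subseteq PB^\times(\A_f)$ be a neat compact open subgroup, and let $C$ be the Shimura curve with
\[ C(\C)=PB^\times(F)\backslash(\C-\mathbf R)\times PB^\times(\A_f)/U. \]
By a \emph{Hecke map} we mean a finite \'etale map $C'\to C$, $[z,b]\mapsto[z,bb_0]$, from a Shimura curve of smaller level.

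\subsection{The motive of a Shimura curve}

We work with Chow motives over $\C$ with complex coefficients. Let $C_i$ be the components of $C$ and $\xi_i$ their canonical classes, scaled to have degree one. The projector
\[ p=\Delta-\sum_i(\xi_i\times C_i+C_i\times\xi_i) \]
defines $h^1(C)$ and sends a point $P$ to $P-\xi_P$. It commutes with Hecke correspondences, since Hecke maps are \'etale. The algebra $\mathrm{End}(h^1(C))$ acts faithfully on $H^1(C,\C)$. So Matsushima's formula and multiplicity one give
\[ h^1(C)=\bigoplus_\pi\pi^U\otimes M_\pi . \]
Here $\pi$ runs over the finite parts of the cuspidal representations of $PB^\times(\A)$ of parallel weight two, and the cohomology of $M_\pi$ has dimension two and lies in degree one. Hence
\begin{equation}\label{dec}
(p\otimes p)\CH^2(C\times C)=\bigoplus_{\pi,\pi'}\pi^U\otimes\pi'^U\otimes\CH^2(M_\pi\otimes M_{\pi'}).
\end{equation}

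The next lemma is the vanishing of the Faber--Pandharipande cycle, which for Shimura curves is due to Qiu \cite{Qiu}. We give a proof in the form that we need.

\begin{lemma}\label{FP}
Let $K_C$ be the canonical class. Then $\delta:=(p\otimes p)\Delta_*K_C$ is zero.
\end{lemma}

\begin{proof}
Let $\tau$ be the correspondence given by two Hecke maps $u_1,u_2:C'\to C$. As $u_1^*K_C=u_2^*K_C$, we have $(\tau\otimes1)\delta=(1\otimes{}^t\tau)\delta$. The $\pi$ are self-dual and pairwise nonisomorphic. By Schur's lemma,
\[ \delta=\sum_\pi\beta_\pi\otimes\delta_\pi,\qquad\delta_\pi\in\CH^2(M_\pi\otimes M_\pi), \]
where $\beta_\pi\in\pi^U\otimes\pi^U$ is dual to the invariant bilinear form $\langle\,,\rangle$ on $\pi$.

This form is symmetric, as can be checked at each finite place $\mathfrak p$. Choose a nonsplit maximal torus of $PB^\times(F_{\mathfrak p})$ and an element $j$ of order two acting on it by inversion. The characters of this compact torus have multiplicity at most one in $\pi_{\mathfrak p}$ \cite{Waldspurger}. So an eigenvector $v$ satisfies $\langle v,jv\rangle\neq0$, while invariance gives $\langle v,jv\rangle=\langle jv,v\rangle$.

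The class $\delta$ is fixed by the exchange of the factors, so $\delta_\pi\in\CH^2(\mathrm{Sym}^2M_\pi)$. The cohomology of $\mathrm{Sym}^2M_\pi$ is the line $\bigwedge^2H^1(M_\pi)$, spanned by a component of the diagonal. This component and the cup product split off a Lefschetz motive $\mathbf L$ from $\mathrm{Sym}^2M_\pi$. The complement is a summand of the motive of a product of curves and has no cohomology, so it is zero by \cite{Kimura}. Since $\CH^2(\mathbf L)=0$, we get $\delta_\pi=0$.
\end{proof}

\subsection{Special points}

Let $V=B$ with its reduced norm, so that $n=m=2$ and $\chi=1$. Then
\[ \G=\{(b_1,b_2)\in B^\times\times B^\times:\mathrm{Nrd}\,b_1=\mathrm{Nrd}\,b_2\}/F^\times, \]
acting by $x\mapsto b_1xb_2^{-1}$, and $\mathcal D$ is the set of pairs $(z_1,z_2)$ of points in the same half-plane. For $g_1,g_2\in PB^\times(\A_f)$ and $K$ small enough, we have a finite \'etale map
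\[ \rho:X\to C\times C,\qquad[(z_1,z_2),(h_1,h_2)]\mapsto([z_1,h_1g_1],[z_2,h_2g_2]). \]

\begin{proposition}\label{kill}
We have $(p\otimes p)\rho_*\SC^2=0$.
\end{proposition}

\begin{proof}
We first consider $c\cdot\SC^1$. The class $-2c$ is the pullback of the canonical class of $C\times C$. So $\rho_*(c^2)$ is a combination of the $\xi_i\times\xi_j$, and these are killed by $p\otimes p$. The stabilizer of a totally positive vector $x$ is $\{(b,x^{-1}bx)\}\simeq PB^\times$. Hence the curve defining $Z(Fx,h)$ is a Shimura curve $C'$, mapped to $C\times C$ by a pair $(u_1,u_2)$ of Hecke maps, and
\[ \rho_*(c\cdot Z(Fx,h))=-(u_1\times u_2)_*\Delta_*K_{C'}. \]
This class is killed by $p\otimes p$, by Lemma \ref{FP} for $C'$. Thus $(p\otimes p)\rho_*$ factors through $Q^2$.

Suppose that the resulting map from $Q^2$ to the $(\pi,\pi')$-summand of \eqref{dec} is nonzero. For almost all $\mathfrak p$, the set $\G(F_{\mathfrak p})/K_{\mathfrak p}$ embeds in the product of two copies of the tree of $\mathrm{PGL}_2(F_{\mathfrak p})$, and each $K_{\mathfrak p}$-orbit is a product of two spheres. So $\rho_*$ intertwines the action of $\He_{\mathfrak p}$ on zero-cycles with that of the corresponding Hecke operators of $C\times C$. These act on the summand through the character $\lambda$ with $t_{\lambda,\mathfrak p}=t_{\pi,\mathfrak p}\otimes t_{\pi',\mathfrak p}$. Therefore $\lambda$ occurs in $Q^2$.

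By Theorem \ref{support}(1), the function $L^S(s,\pi\times\pi')$ vanishes at $s=1$. But this is the Rankin--Selberg $L$-function of the Jacquet--Langlands transfers of $\pi$ and $\pi'$, which are unitary and cuspidal. At $s=1$ it has a pole if $\pi=\pi'$ and is nonzero otherwise (\cite{JS81}, \cite{Shahidi}). This is a contradiction.
\end{proof}

\begin{theorem}\label{product}
Every special closed point $z$ of $C\times C$ satisfies $(p\otimes p)z=0$. A zero-cycle supported on special points, with degree zero and torsion Albanese image on each geometric component, is torsion.
\end{theorem}

\begin{proof}
Let $E\subseteq B$ be the CM field of $z$ and let $z_0,\bar z_0$ be the fixed points of $E^\times$. Then $z$ has a geometric point of the form $([z_0,g_1],[z_0,g_2])$. By the theory of canonical models, its Galois orbit over $F$ consists of the points
\[ ([w,tg_1],[w,tg_2]),\qquad w\in\{z_0,\bar z_0\},\quad t\in(E\otimes\A_f)^\times. \]
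The plane $E\subseteq V$ is totally positive, and $\G_E$ is $E^\times/F^\times$, embedded diagonally. So $\rho_*Z(E,1)$ is a positive multiple of $z$, and the first assertion follows from Proposition \ref{kill}.

For the second, write
\[ P\times Q=(p\otimes p)(P\times Q)+(P-\xi_P)\times\xi_Q+\xi_P\times(Q-\xi_Q)+\xi_P\times\xi_Q \]
and sum over the given cycle. The first terms add up to zero by what precedes. The middle ones do so by the hypothesis on the Albanese images, and the last ones by the hypothesis on the degrees.
\end{proof}

We end with a consequence for elliptic curves. Let $A,A'$ be elliptic curves over $F$, with homomorphisms $\phi,\phi'$ from the Jacobian of $C$, defined over $F$. Let $P,Q$ have complex multiplication by $E$, and let $H\supseteq E$ be a finite Galois extension of $F$ over which they are defined. Consider the Heegner points
\[ y=\mathrm{Tr}_{H/E}\,\phi(P-\xi_P)\in A(E)\otimes\Q,\qquad y'=\mathrm{Tr}_{H/E}\,\phi'(Q-\xi_Q)\in A'(E)\otimes\Q . \]

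\begin{corollary}\label{elliptic}
Suppose that $A(F)\otimes\Q=\Q y$ and $A'(F)\otimes\Q=\Q y'$. Then every zero-cycle on $A\times A'$ which is supported on $F$-rational points, and has degree zero and sum zero, is torsion.
\end{corollary}

\begin{proof}
Identify each elliptic curve with its group of divisor classes of degree zero. Apply Theorem \ref{product} to the pairs $(P,Q^\sigma)$ for $\sigma\in\mathrm{Gal}(H/E)$, add the relations, and apply $\phi\otimes\phi'$. As $y$ and $y'$ are fixed by $\mathrm{Gal}(E/F)$, we get $2\,y\times y'=0$. By bilinearity, $([a]-[0])\times([a']-[0])$ is torsion for all $a\in A(F)$ and $a'\in A'(F)$. These products generate the classes of the zero-cycles in the statement.
\end{proof}

\end{document}
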